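\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sq}{/\!\!/}

\title{Evens norm, transfers and the Balmer spectrum of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and $p$ a prime. We prove that a function $t$ on the conjugacy classes of subgroups of $G$ gives the chromatic types of the geometric fixed points of a finite $p$--local $G$--spectrum if and only if $t(H)\le t(K)+1$ whenever $H$ is normal in $K$ and $K/H$ is a cyclic $p$--group. This determines the Balmer spectrum of finite $G$--spectra for every finite group. In particular, for a $p$--group $G$, the shift in height in the chromatic Smith theorem for $H\le G$ is the least length of a subnormal series from $H$ to $G$ with cyclic factors. The proof rests on congruences satisfied by Evens norms and transfers in telescopically localized stable cohomotopy.
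\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a finite group $G$. For a finite $p$--local $G$--spectrum $X$ and a subgroup $H$, let $t_X(H)$ be the type of the geometric fixed point spectrum $\Phi^HX$. Thus $K(n)_*\Phi^HX\ne0$ exactly when $n\ge t_X(H)$, and $t_X(H)=\infty$ means that $\Phi^HX=0$. Balmer and Sanders \cite{BS} showed that the prime ideals of the category of such $X$ are the
$$\cP(H,n)=\{X\mid K(n)_*\Phi^HX=0\},\qquad 0\le n\le\infty,$$
and that the topology of the Balmer spectrum is determined by the inclusions among them. They posed the problem of finding these inclusions. For a $p$--group $G$ it amounts to computing the least integer $r=r_n(G,H)$ for which
$$K(n+r)_*\Phi^HX=0\quad\Longrightarrow\quad K(n)_*\Phi^GX=0$$
for all finite $X$. These implications are the chromatic forms of Smith's fixed point theorem.

The problem was solved in \cite{BS} for groups of square-free order, and it was conjectured there that $r_n(G,H)=\log_p[G:H]$. Barthel, Hausmann, Naumann, Nikolaus, Noel and Stapleton \cite{B6} proved instead that $r_n(G,H)$ is the rank of $G/H$ when $G$ is abelian; see \cite{BGH} for compact abelian Lie groups. For $H\le K$, write $\cyc(K,H)$ for the least $k$ such that there is a series
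$$H=H_0\triangleleft H_1\triangleleft\dots\triangleleft H_k=K$$
whose factors are cyclic $p$--groups, and $\cyc(K,H)=\infty$ if there is none. Set $\cyc(K)=\cyc(K,1)$. The abelian case shows that $r_n(G,H)$ is at most $\cyc(G,H)$, and at least the rank of any abelian quotient of $G$ in which $H$ dies. Kuhn and Lloyd \cite{KL} showed that this lower bound is not always attained, and solved the problem for extraspecial $2$--groups. To our knowledge the general case has remained open. For example, if $G$ is extraspecial of order $p^3$ and exponent $p$, the two bounds for $r_n(G,1)$ are $2$ and $3$.

Our aim is to show that $r_n(G,H)=\cyc(G,H)$ always, and to describe all the functions $t_X$ for every finite group.

The use of norms is suggested by Minh's work on extraspecial groups \cite{Mi}. There, classes are built from the Evens norm \cite{E} and from transfers, they are compared modulo nilpotent elements by restriction to subgroups, and the result is a recursion on the rank. We work in $T(m)$--local cohomotopy. Our classes come from the wreath product construction underlying the Evens norm, followed by the transfer for the symmetric group. Restriction to the trivial subgroup decides which of them are units. This gives a numerical identity for a certain pro-$p$ group, and a recursion shows that this group is an iterated extension of copies of $\Z_p$.

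Several further ideas are borrowed. The link between the Balmer spectrum and Tate constructions is due to \cite{BS,B6}. The use of wreath products to produce units in the $T(m)$--local sphere, detected in Morava $E$--theory, is due to Carmeli, Schlank and Yanovski \cite{CSY}. Symmetric powers modulo $p$ are used to define a $p$--adic invariant in \cite{BSSW}. Proposition \ref{compare} is a telescopic substitute for the character maps of \cite{HKR,St}.

Section \ref{s2} recalls what we need about norms and transfers. In Section \ref{s3} we prove a congruence for Euler characteristics (Theorem \ref{congruence}) and apply it to symmetric powers (Corollary \ref{identity}). In Section \ref{s4} we deduce that the proper Tate construction for a group $W$ lowers the height of $L_m^f\Sph$ by at least $\cyc(W)$ (Theorem \ref{blue}). The last section gives the classification (Theorem \ref{main} and Corollary \ref{primes}).

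Throughout, spectra are $p$--local, $G$--spectra are genuine, and finite means compact. We write $T(m)$ for the telescope of a finite ring spectrum of type $m$, $L_m^f$ for finite localization away from the spectra of type $>m$, and $E_n$ for Morava $E$--theory, with $E_0=H\mathbb Q$. Subgroups, homomorphisms and actions of profinite groups are closed or continuous. We use the nilpotence theorem in this form: a ring spectrum is zero if it is $K(i)$--acyclic for all $0\le i\le\infty$ \cite[Theorem 3]{HS}.

\section{Evens norm and geometric fixed points}\label{s2}

For a spectrum $M$ with an action of $G$, set
$$b_G(M)=F(EG_+,M),\qquad \tau_G(M)=\Phi^Gb_G(M).$$
If no action is specified, it is trivial. The canonical map $M_{hG}\to M^{hG}$ will be called the transfer, and its cofiber is $M^{tG}$. The word norm is kept for the multiplicative induction $N_K^G$, the homotopical form of the Evens norm. We write $W_GH=N_G(H)/H$. The following facts are standard; see \cite{LMS,GM} and, for (iv), \cite{HHR}.

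\begin{prop}\label{basic}\quad
\begin{enumerate}
\item The functor $\tau_G$ is exact and lax symmetric monoidal. It is zero if $G$ is not a $p$--group. For a commutative ring spectrum $R$ and $N\triangleleft G$, there is a ring map $\tau_{G/N}(R)\to\tau_G(R)$.
\item If $X$ is a finite $G$--spectrum, then $b_G(M)\wedge X\simeq b_G(M\wedge X)$.
\item Let $\cF\subset\cF'$ be families such that no member of $\cF'\setminus\cF$ properly contains another. Let $M$ be a $G$--spectrum with $\Phi^HM=0$ for $H\notin\cF'\setminus\cF$. Then, with $H$ running over the conjugacy classes in $\cF'\setminus\cF$,
$$M^G\simeq\bigvee_{(H)}(\Phi^HM)_{hW_GH},\qquad F(E\cF'_+,M)^G\simeq\prod_{(H)}(\Phi^HM)^{hW_GH},$$
and the natural map between them is the sum of the transfers. Consequently, for any $G$--spectrum $M$, the spectrum $M^G$ has a finite filtration with quotients $(\Phi^HM)_{hW_GH}$.
\item If $X$ is a finite $K$--spectrum, $K\le G$, then $N_K^GX$ is finite, its underlying spectrum is $X^{\wedge[G:K]}$, and $\Phi^GN_K^GX\simeq\Phi^KX$.
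\end{enumerate}
\end{prop}

\begin{thm}[\cite{B6}]\label{abelian}
Let $A$ be an abelian $p$--group of rank $k$. Every finite $A$--spectrum satisfies $t_X(1)\le t_X(A)+k$. For each $0\le n<\infty$ there is one with $t_X(A)=n$ and $t_X(1)=n+k$.
\end{thm}

For a finite groupoid $Y$, let $\chi_n(Y)$ be the number of isomorphism classes of continuous functors $B\Z_p^n\to Y$. The dimension of a dualizable object is the trace of its identity map, an endomorphism of the unit.

\begin{prop}\label{ambi}
Let $\mathcal C$ be the category of $T(m)$--local spectra, or of $K(n)$--local modules over a $K(n)$--local commutative ring spectrum. Let $\one$ be its unit and let $Y,Y'$ be finite groupoids.
\begin{enumerate}
\item For any object with an action of a finite group, the transfer, formed in $\mathcal C$, is an equivalence \cite{HSa,K}.
\item The object $\one^Y$ is dualizable and self-dual, compatibly with any action of a finite group on $Y$. It is preserved by colimit-preserving symmetric monoidal functors between such categories, and $\one^Y\otimes\one^{Y'}\simeq\one^{Y\times Y'}$ \cite{CSY}.
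\item The dimension of $E_n^Y$ is the integer $\chi_n(Y)\in\pi_0E_n$.
\end{enumerate}
\end{prop}

Part (iii) holds because $E_n^*(Y)$ is finitely generated over the regular ring $E_n^*$, and by \cite{HKR} it has rank $\chi_n(Y)$ in even degrees and rank $0$ in odd degrees. The next lemma is from \cite{CSY}; we recall the proof.

\begin{lem}\label{unit}
Let $R=L_{T(m)}\Sph$. An element of $\pi_0R^{BG}$ is a unit if its image under $\pi_0R^{BG}\to\pi_0R\to\pi_0E_m$ is a unit.
\end{lem}

\begin{proof}
The element is an equivariant self-map of $R$. Its cofiber $C$ is a $K(m)$--acyclic dualizable $T(m)$--local spectrum. So the ring spectrum $D=F(C,C)\simeq L_{T(m)}(C\wedge C^\vee)$ is $K(m)$--acyclic. By the nilpotence theorem $T(m)\wedge D=0$. Hence $D=0$ and $C=0$.
\end{proof}

\section{Euler characteristics of symmetric powers}\label{s3}

In this section we fix $m\ge1$ and $0\le n\le m$, and set $R=L_{T(m)}\Sph$. Call a finite group $W$ \emph{visible} if $K(n)_*\tau_W(R)\ne0$.

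\begin{lem}\label{rank}
A visible group $W$ is a $p$--group, its quotients are visible, and each of its subgroups is generated by $m-n$ elements.
\end{lem}

\begin{proof}
The first two claims follow from Proposition \ref{basic}(i). Suppose that $K\le W$ maps onto $A=(\Z/p)^{m-n+1}$. By Theorem \ref{abelian} there is a finite $A$--spectrum with types $n$ at $A$ and $m+1$ at $1$. Inflate it to $K$ and let $X$ be its norm to $W$. Then $t_X(W)=n$ and $t_X(1)=m+1$. Since $R$ is an $L_m^f\Sph$--module, $R\wedge X=0$. By Proposition \ref{basic}(ii), $\tau_W(R)\wedge\Phi^WX=0$. The K\"unneth formula now gives $K(n)_*\tau_W(R)=0$, a contradiction.
\end{proof}

Call a pro-$p$ group visible if all its finite quotients are. By Lemma \ref{rank} such a group has rank at most $m-n$, that is, all its closed subgroups are generated by $m-n$ elements \cite[Proposition 3.11]{DDMS}. A visible pro-$p$ group $\Lambda$ is \emph{maximal} if every surjection onto $\Lambda$ from a visible pro-$p$ group is an isomorphism.

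\begin{lem}\label{maximal}
Every visible finite group $W$ is a quotient of a maximal visible pro-$p$ group.
\end{lem}

\begin{proof}
Choose a surjection $F\to W$, with $F$ the free pro-$p$ group on $m-n$ generators. Consider the closed normal subgroups $N$ of $F$ which lie in the kernel and for which $F/N$ is visible. This set is closed under intersections of chains, because an open subgroup containing the intersection of a chain contains one of its members. Let $N$ be a minimal element and set $\Lambda=F/N$.

Let $\Lambda'\to\Lambda$ be a surjection with $\Lambda'$ visible. Since $\Lambda'$ is generated by $m-n$ elements, linear algebra in the Frattini quotients shows that $F\to\Lambda$ lifts to a surjection $F\to\Lambda'$. Its kernel lies in $N$, and so equals $N$.
\end{proof}

From now on $\Lambda$ is a maximal visible pro-$p$ group. Let $\Pi$ be a finite group. Say that a finite quotient $W$ of $\Lambda$ is \emph{fine for $\Pi$} if
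\begin{itemize}
\item every homomorphism $\Lambda\to\Pi$ factors through $W$, and
\item every visible subgroup of $W\times\Pi$ which projects onto $W$ is the graph of a homomorphism $W\to\Pi$.
\end{itemize}

\begin{lem}\label{fine}
The quotient $\Lambda/U$ is fine for $\Pi$ for all sufficiently small open normal subgroups $U$.
\end{lem}

\begin{proof}
The first condition holds for small $U$ since $\Lambda$ is finitely generated. Let $\mathcal B_U$ be the finite set of visible subgroups of $\Lambda/U\times\Pi$ which project onto $\Lambda/U$ and meet $\Pi$ nontrivially. Taking images gives maps $\mathcal B_{U'}\to\mathcal B_U$ for $U'\le U$, by Lemma \ref{rank}. So it suffices to show that some $\mathcal B_U$ is empty.

If none is empty, there is a compatible system of subgroups $K_U\in\mathcal B_U$. Its limit $\Lambda'\le\Lambda\times\Pi$ is a visible pro-$p$ group which projects onto $\Lambda$. The kernel $\bigcap_U(K_U\cap\Pi)$ is nontrivial, because $\Pi$ is finite. This contradicts maximality.
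\end{proof}

Let $W$ be a finite quotient of $\Lambda$, let $T$ be a finite $(W\times\Pi)$--set, and let $Y=T\sq\Pi$ be the action groupoid. Then $W$ acts on $Y$ and on $R^Y$. For $\phi\colon W\to\Pi$ write $K_\phi$ for the graph of $\phi$ and $C_\phi$ for the centralizer of its image. The homotopy fixed points of $Y$ are
$$Y^{hW}=\coprod_{(\phi)}T^{K_\phi}\sq C_\phi,$$
where $\phi$ runs over conjugacy classes of homomorphisms.

For a $T(m)$--local spectrum $M$ with an action of $W$, set
$$\Psi(M)=L_{K(n)}\bigl(E_n\wedge\tau_W(M)\bigr),\qquad B=\Psi(R).$$
The commutative $E_n$--algebra $B$ is nonzero, since $W$ is visible. We regard $\Psi$ as an exact, lax symmetric monoidal functor to $K(n)$--local $B$--modules. Each point of $Y^{hW}$ gives an equivariant ring map $R^Y\to R$. These assemble to a map of commutative $B$--algebras
$$c_Y\colon\Psi(R^Y)\longrightarrow B^{Y^{hW}},$$
which is natural in $Y$.

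\begin{prop}\label{compare}
If $W$ is fine for $\Pi$, then $c_Y$ is an equivalence.
\end{prop}

\begin{proof}
Set $\Gamma=W\times\Pi$. Let $\cF$ be the family of subgroups of $\Gamma$ which do not project onto $W$, and let $\cF'$ consist of $\cF$ and the graphs $K_\phi$. Put
$$M=\widetilde E\cF\wedge b_\Gamma(R^T).$$
We have $b_W(R^Y)=b_\Gamma(R^T)^\Pi$, so the projection formula gives $\tau_W(R^Y)=M^\Gamma$. For $K\notin\cF$ we have $\Phi^KM=\tau_K(R)^{T^K}$, by Proposition \ref{basic}(ii).

The normalizer of $K_\phi$ is $K_\phi\times C_\phi$. Its Weyl group $C_\phi$ acts on $\Phi^{K_\phi}M=\tau_W(R)^{T^{K_\phi}}$ through the set $T^{K_\phi}$ alone. The component of $c_Y$ at $\phi$ is induced by the equivariant map $T^{K_\phi}\sq C_\phi\to Y$, that is, by the canonical map
$$M^\Gamma\longrightarrow(\Phi^{K_\phi}M)^{hC_\phi}.$$

No subgroup outside $\cF'$ is visible, since $W$ is fine. Hence $(\widetilde E\cF'\wedge M)^\Gamma$ is $K(n)$--acyclic, by the filtration in Proposition \ref{basic}(iii). We may therefore replace $M^\Gamma$ by
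$$(E\cF'_+\wedge M)^\Gamma=\bigvee_{(\phi)}(\Phi^{K_\phi}M)_{hC_\phi}.$$
By the same proposition, $c_Y$ is then the sum of the transfers for the $K(n)$--local objects $L_{K(n)}(E_n\wedge\Phi^{K_\phi}M)$. These are equivalences by Proposition \ref{ambi}(i).
\end{proof}

Let $L$ be a finitely generated pro-$p$ group acting on $T$ and commuting with $\Pi$. Write $\chi(L,Y)$ for the number of $\Pi$--orbits of pairs $(\phi,x)$, where $\phi\colon L\to\Pi$ is a homomorphism and $x\in T$ is fixed by its graph. In what follows, the direct factors $\Z_p^r$ always act trivially. Thus $\chi(\Z_p^m,Y)=\chi_m(Y)$.

\begin{thm}\label{congruence}
Let $\Pi$ be a finite group, $T$ a finite $(\Lambda\times\Pi)$--set and $Y=T\sq\Pi$. Then
$$\chi(\Lambda\times\Z_p^n,Y)\equiv\chi(\Z_p^m,Y)\pmod p.$$
\end{thm}

\begin{proof}
By Lemma \ref{fine}, choose a finite quotient $W$ of $\Lambda$ through which the action on $T$ factors, and which is fine for both $\Pi$ and $\Pi\times\Pi$. Set $Z=Y^{hW}$. Then $\chi(\Lambda\times\Z_p^n,Y)=\chi_n(Z)$.

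By Proposition \ref{ambi}(ii), $M=R^Y$ is a self-dual object among $T(m)$--local spectra with an action of $W$, and $M\otimes M=R^{Y\times Y}$. Let $d\in\pi_0R^{BW}$ be its dimension. Under the equivalences $c_Y$ and $c_{Y\times Y}$, the structure map
$$\Psi(M)\otimes_B\Psi(M)\longrightarrow\Psi(M\otimes M)$$
becomes the equivalence $B^Z\otimes_BB^Z\to B^{Z\times Z}$. Indeed both maps are induced by the two projections. So $\Psi$ carries the evaluation and coevaluation of $M$ to duality data for $\Psi(M)$; the triangle identities follow from the associativity of the lax structure. By Proposition \ref{ambi}(ii) and (iii),
$$\Psi(d)=\dim B^Z=\chi_n(Z)\quad\text{in }\pi_0B.$$
For the same reason the image of $d$ in $\pi_0E_m$ is $\chi_m(Y)$.

Suppose that $\chi_m(Y)-\chi_n(Z)$ is prime to $p$. Then $d-\chi_n(Z)$ is an equivariant automorphism of $R$, by Lemma \ref{unit}. But $\Psi$ takes it to the zero endomorphism of $B\ne0$. This is impossible.
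\end{proof}

We apply this to $Y_N=S^N\sq\Sigma_N$, for a finite $\Lambda$--set $S$. The object $R^{Y_N}$ is the wreath power $(R^S)^{\otimes N}$ of Evens' construction, pushed down along $\Sigma_N$. For a finitely generated pro-$p$ group $L$ and a finite $L$--set $S$, define
$$e(L,S)=\sum_{(U,s)}[L:U]\ \in\ \Z_p .$$
The sum runs over the $L$--orbits of pairs $(U,s)$, with $U$ open in $L$ and $s\in S^U$. These orbits correspond to the isomorphism classes of transitive finite $L$--sets over $S$. The sum converges, because $L$ has finitely many open subgroups of each index.

The subgroups of $\Z_p^r$, counted by index $p^i$ with weight $x^i$, have generating function $\prod_{k=0}^{r-1}(1-p^kx)^{-1}$. Taking $x=p$ gives, for a set $S$ with trivial action,
$$e(\Z_p^r,S)=\epsilon_r|S|,\qquad \epsilon_r=\prod_{k=1}^r(1-p^k)^{-1}.$$
The numbers $\epsilon_r$, $r\ge0$, are nonzero and distinct.

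\begin{cor}\label{identity}
For every finite $\Lambda$--set $S$ we have $e(\Lambda\times\Z_p^n,S)=\epsilon_m|S|$.
\end{cor}

\begin{proof}
The number $\chi(L,Y_N)$ counts the isomorphism classes of $L$--sets over $S$ with $N$ elements. Decompose these into orbits, and use $1-x^{p^i}\equiv(1-x)^{p^i}$ modulo $p$. We get
$$\sum_{N\ge0}\chi(L,Y_N)x^N=\prod_{(U,s)}\bigl(1-x^{[L:U]}\bigr)^{-1}=(1-x)^{-e(L,S)}\quad\text{in }\mathbb F_p[[x]].$$
By Theorem \ref{congruence} the series for $L=\Lambda\times\Z_p^n$ and for $L=\Z_p^m$ are equal. The map $a\mapsto(1-x)^a$ from $\Z_p$ to $\mathbb F_p[[x]]$ is injective, so the exponents are equal.
\end{proof}

\section{The height of $\tau_W(L_m^f\Sph)$}\label{s4}

We now prove the following blue shift theorem.

\begin{thm}\label{blue}
Let $W$ be a finite group, $0\le m<\infty$ and $0\le n\le\infty$. If $K(n)_*\tau_W(L_m^f\Sph)\ne0$, then $n\le m$ and $\cyc(W)\le m-n$.
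\end{thm}

The proof needs two lemmas on pro-$p$ groups. For a finitely generated pro-$p$ group $M$ and a finite $M$--set $S$, let $a_i(M,S)$ be the number of pairs $(V,s)$, with $V$ open of index $p^i$ in $M$ and $s\in S^V$.

\begin{lem}\label{limit}
Let $L$ be a finitely generated normal subgroup of $M$ with $M/L\cong\Z_p$. Then $a_i(M,S)$ converges in $\Z_p$ to $e(L,S)$ as $i\to\infty$.
\end{lem}

\begin{proof}
Choose $\sigma\in M$ mapping to a generator of $M/L$. Fix a pair $(U,s)$ for $L$ with $[L:U]=p^{i-b}$, $b\ge0$, and let $L_{U,s}$ be its stabilizer in $L$. We count the subgroups $V$ of index $p^i$ in $M$ which fix $s$ and satisfy $V\cap L=U$. They are the groups $U\overline{\langle g\rangle}$, where $g\in L\sigma^{p^b}$ normalizes $U$ and fixes $s$. Two elements $g$ give the same group exactly when they lie in the same coset of $U$.

Such a $g$ exists if and only if $\sigma^{p^b}$ preserves the $L$--orbit of $(U,s)$. In that case there are $[L_{U,s}:U]$ subgroups $V$. So the whole orbit of $(U,s)$ contributes either $[L:U]$ or $0$ to $a_i(M,S)$.

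The group $M$ acts continuously on the finite set of pairs with a given index. Hence each orbit contributes $[L:U]$ once $i$ is large. For any $c$, all but finitely many orbits have $[L:U]$ divisible by $p^c$. So $a_i(M,S)\equiv e(L,S)$ modulo $p^c$ for large $i$.
\end{proof}

\begin{lem}\label{poly}
Let $\Lambda$ be a pro-$p$ group of finite rank. Suppose that $e(\Lambda\times\Z_p^n,S)=\epsilon_m|S|$ for every finite $\Lambda$--set $S$. Then there is a series
$$\Lambda=\Lambda_0\triangleright\Lambda_1\triangleright\dots\triangleright\Lambda_{m-n}=1$$
in which every factor is isomorphic to $\Z_p$.
\end{lem}

\begin{proof}
Suppose that $\Lambda_0,\dots,\Lambda_k$ have been found, with factors $\Z_p$, and that
\begin{equation}\label{eq}
e(\Lambda_k\times\Z_p^{n+k},S)=\epsilon_m|S|\qquad\text{for every finite $\Lambda$--set }S.
\end{equation}
This holds for $k=0$. Assume that $\Lambda_k\ne1$. Set $r=n+k+1$ and $M=\Lambda_k\times\Z_p^r$. By Lemma \ref{limit} and \eqref{eq},
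\begin{equation}\label{eq2}
\lim_i a_i(M,S)=\epsilon_m|S|.
\end{equation}

Let $u_i$ be the number of subgroups of index $p^i$ in $M$ which project onto $\Lambda_k$. We claim that $u_i\to0$ in $\Z_p$. Choose a finite quotient $W=\Lambda/U$ such that $U\cap\Lambda_k$ lies in the Frattini subgroup of $\Lambda_k$. The image $W_k$ of $\Lambda_k$ in $W$ is nontrivial. The table of marks of $W$ is invertible over $\mathbb Q$. So there are finite $W$--sets $S,S'$ and an integer $N>0$ such that, for $J\le W$,
$$|S^J|-|S'^J|=\begin{cases}N&\text{if $J$ is conjugate to }W_k,\\0&\text{otherwise.}\end{cases}$$
In particular $|S|=|S'|$. The image in $W$ of a subgroup of $M$ is conjugate to $W_k$ exactly when that subgroup projects onto $\Lambda_k$. Thus $Nu_i=a_i(M,S)-a_i(M,S')$, and the claim follows from \eqref{eq2}.

Next we show that the abelianization of $\Lambda_k$ is infinite. By Goursat's lemma, an open subgroup of $M$ which projects onto $\Lambda_k$ is given by three data: an open subgroup $P\le\Z_p^r$, an open normal subgroup $D\le\Lambda_k$, and a surjection $P\to\Lambda_k/D$. Its index is $[\Z_p^r:P][\Lambda_k:D]$. Since $P\cong\Z_p^r$, the number $\nu(D)$ of such surjections does not depend on $P$. It is zero unless $\Lambda_k/D$ is abelian.

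If the abelianization were finite, only finitely many $D$ would occur. Writing $[\Lambda_k:D]=p^{\delta(D)}$, Lemma \ref{limit} would then give
$$u_i=\sum_D\nu(D)\,a_{i-\delta(D)}(\Z_p^r,\mathrm{pt})\ \longrightarrow\ \epsilon_{r-1}\sum_D\nu(D).$$
The last sum is a positive integer, since $\nu(\Lambda_k)=1$. This contradicts $u_i\to0$.

Hence there is a surjection $\Lambda_k\to\Z_p$. Let $\Lambda_{k+1}$ be its kernel, which is finitely generated because $\Lambda$ has finite rank. Apply Lemma \ref{limit} to the subgroup $\Lambda_{k+1}\times\Z_p^r$ of $M$. Together with \eqref{eq2}, it gives \eqref{eq} for $k+1$.

A pro-$p$ group of finite rank has a finite dimension, which is additive in extensions \cite[Theorem 4.8]{DDMS}. So the process stops, at some $k$ with $\Lambda_k=1$. Then \eqref{eq}, for $S$ a point, reads $\epsilon_{n+k}=\epsilon_m$. Therefore $k=m-n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blue}]
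Set $R_k=L_{T(k)}\Sph$. The chromatic fracture square exhibits $L_k^f\Sph$ as the pullback of
$$R_k\longrightarrow L_{k-1}^fR_k\longleftarrow L_{k-1}^f\Sph .$$
So $L_m^f\Sph$ is a finite extension of modules over the rings $R_0,\dots,R_m$. The functor $\tau_W$ is exact and takes $R_k$--modules to $\tau_W(R_k)$--modules. Hence $K(n)_*\tau_W(R_k)\ne0$ for some $k\le m$. As $\tau_W(R_k)$ is an $L_k^f\Sph$--algebra, we have $n\le k$.

If $k=0$, then $R_k$ is rational and $W$ must be trivial. If $k\ge1$, we use Section \ref{s3} with $k$ in place of $m$. The group $W$ is visible, so it is a quotient of a maximal visible pro-$p$ group $\Lambda$, which has finite rank. By Corollary \ref{identity} and Lemma \ref{poly}, $\Lambda$ has a subnormal series of length $k-n$ with factors $\Z_p$. The image of this series in $W$ shows that $\cyc(W)\le k-n\le m-n$.
\end{proof}

\section{The Balmer spectrum}\label{s5}

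Let $G$ be any finite group. Call a function $t$ from the conjugacy classes of subgroups of $G$ to $\{0,1,\dots,\infty\}$ \emph{admissible} if
$$t(H)\le t(K)+1\quad\text{whenever $H\triangleleft K$ and $K/H$ is a cyclic $p$--group.}$$
Such a function satisfies $t(H)\le t(K)+\cyc(K,H)$ for all $H\le K$.

\begin{thm}\label{main}
A function $t$ is equal to $t_X$ for some finite $p$--local $G$--spectrum $X$ if and only if it is admissible.
\end{thm}

\begin{proof}
Each $t_X$ is admissible, by Theorem \ref{abelian} applied to the $K/H$--spectrum $\Phi^HX$.

Conversely, let $t$ be admissible. Let $\cF\subset\cF'$ be families which differ by the conjugacy class of a subgroup $H$. Suppose that $X$ is finite and that $t_X=t$ outside $\cF'$. We shall find a finite $G$--spectrum whose type function agrees with $t$ outside $\cF$. The theorem then follows by induction, starting from the family of all subgroups and $X=0$.

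It is enough to find a finite $X'$ with $t_{X'}=t$ outside $\cF'$ and $t_{X'}(H)\ge t(H)$. Indeed, if $t(H)$ is finite, we can then add a wedge summand $G/H_+\wedge Q$, with $Q$ a finite spectrum of type $t(H)$. If $t(H)=0$ we take $X'=X$. Otherwise set $m=t(H)-1$, and let $L_\infty^f$ mean the identity.

Let $L$ be the finite localization of $G$--spectra away from the tensor ideal generated by the $G/J_+$, $J\in\cF$, and by $G/H_+\wedge Q$. The last generator is omitted if $m=\infty$. Then $L$ is smashing, and
$$\Phi^JL\Sph=\begin{cases}0&J\in\cF,\\ L_m^f\Sph&J\text{ conjugate to }H,\\ \Sph&J\notin\cF'.\end{cases}$$
Consider the cofiber sequence of $L$--local $G$--spectra
\begin{equation}\label{cof}
M\longrightarrow LX\longrightarrow C,\qquad M=E\cF'_+\wedge LX,\quad C=\widetilde E\cF'\wedge X.
\end{equation}
We show that it splits. Set $W=W_GH$ and $Z=\Phi^H(X^\vee\wedge X)$, a finite $W$--spectrum. Proposition \ref{basic}(iii), applied to $X^\vee\wedge M$, gives
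$$F(C,\Sigma M)^G=\Sigma F(\widetilde E\cF',X^\vee\wedge M)^G\simeq(L_m^f\Sph\wedge Z)^{tW}.$$
By Proposition \ref{basic}(ii), the right side is $\bigl(\widetilde EW\wedge b_W(L_m^f\Sph)\wedge Z\bigr)^W$. So it vanishes provided that the ring spectrum
$$A_K=\tau_{K/H}(L_m^f\Sph)\wedge(\Phi^KX)^\vee\wedge\Phi^KX$$
is zero for each $K$ with $H<K\le N_G(H)$. Such a $K$ lies outside $\cF'$, so $\Phi^KX$ has type $t(K)$.

If $K/H$ is not a $p$--group, then $A_K=0$ by Proposition \ref{basic}(i). If it is a $p$--group and $m=\infty$, then $t(K)=\infty$ by admissibility, and again $A_K=0$. Finally let $m$ be finite, and suppose that $K(n)_*A_K\ne0$ for some $0\le n\le\infty$. Then $t(K)\le n$, while Theorem \ref{blue} gives $n\le m$ and $\cyc(K/H)\le m-n$. Hence
$$t(H)\le t(K)+\cyc(K,H)\le m,$$
which is false. So $A_K=0$ by the nilpotence theorem, and \eqref{cof} splits.

Thus $LX\simeq M\vee C$. The cofiber of the idempotent endomorphism of $LX$ with image $M$ is $C\vee\Sigma C$. By Neeman's localization theorem \cite[Theorem 2.1]{N}, the quotient of the category of finite $G$--spectra by the $L$--acyclic ones is a full triangulated subcategory of the $L$--local category. Hence $C\vee\Sigma C\simeq LX'$ for some finite $X'$. We have $\Phi^KX'\simeq\Phi^KX\vee\Sigma\Phi^KX$ for $K\notin\cF'$, and $L_m^f\Phi^HX'=0$. So $X'$ is as required.
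\end{proof}

\begin{cor}\label{primes}
Let $H,K$ be subgroups of a finite group $G$, and let $0\le m,n<\infty$.
\begin{enumerate}
\item $\cP(H,m)\subset\cP(K,n)$ if and only if some conjugate $H^g$ lies in $K$ and satisfies $\cyc(K,H^g)\le m-n$.
\item If $G$ is a $p$--group, then $r_n(G,H)=\cyc(G,H)$. In particular this number does not depend on $n$.
\item The thick tensor ideals of finite $p$--local $G$--spectra are the classes $\{X\mid t_X\ge t\}$, one for each admissible function $t$.
\end{enumerate}
\end{cor}

\begin{proof}
The condition in (i) is sufficient because each $t_X$ is admissible. For the converse set
$$t(J)=n+\min\{\cyc(K,J^g)\mid J^g\le K\},$$
the minimum of the empty set being $\infty$. This function is admissible and $t(K)=n$. If the condition fails, then $t(H)>m$. An $X$ with $t_X=t$ then lies in $\cP(H,m)$ but not in $\cP(K,n)$. Part (ii) is the case $K=G$.

For (iii), every thick tensor ideal is an intersection of primes \cite{BS}. So it equals $\{X\mid t_X\ge t\}$, where $t$ is the pointwise minimum of the type functions of its members, and this $t$ is admissible. Distinct admissible functions give distinct ideals, by Theorem \ref{main}.
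\end{proof}

By \cite{BS}, the Balmer spectrum of finite $G$--spectra is assembled from these $p$--local spectra, so it is now known for every finite group.

\begin{rem}
The formula $r_n(G,H)=\log_p[G:H]$ conjectured in \cite{BS} holds for all subgroups $H$ of a nontrivial $p$--group $G$ exactly when $G$ has exponent $p$. For the extraspecial group of order $p^{2k+1}$ and exponent $p$, we get $r_n(G,1)=2k+1$.

In general $r_n(G,1)$ is at least the derived length of $G$. So it is not bounded in terms of the ranks of the subgroups of $G$. For $p$ odd, the finite quotients of the kernel of $SL_2(\Z_p)\to SL_2(\mathbb F_p)$ have unbounded derived length, although all their subgroups are generated by three elements.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BS} P Balmer, B Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. 208 (2017) 283--326.

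\bibitem{BGH} T Barthel, J\,P\,C Greenlees, M Hausmann, \emph{On the Balmer spectrum for compact Lie groups}, Compos. Math. 156 (2020) 39--76.

\bibitem{B6} T Barthel, M Hausmann, N Naumann, T Nikolaus, J Noel, N Stapleton, \emph{The Balmer spectrum of the equivariant homotopy category of a finite abelian group}, Invent. Math. 216 (2019) 215--240.

\bibitem{BSSW} T Barthel, T\,M Schlank, N Stapleton, J Weinstein, \emph{On the rationalization of the $K(n)$--local sphere}, arXiv:2402.00960.

\bibitem{CSY} S Carmeli, T\,M Schlank, L Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. 228 (2022) 1145--1254.

\bibitem{DDMS} J\,D Dixon, M\,P\,F du Sautoy, A Mann, D Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press (1999).

\bibitem{E} L Evens, \emph{A generalization of the transfer map in the cohomology of groups}, Trans. Amer. Math. Soc. 108 (1963) 54--65.

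\bibitem{GM} J\,P\,C Greenlees, J\,P May, \emph{Generalized Tate cohomology}, Mem. Amer. Math. Soc. 113 (1995), no. 543.

\bibitem{HHR} M\,A Hill, M\,J Hopkins, D\,C Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016) 1--262.

\bibitem{HKR} M\,J Hopkins, N\,J Kuhn, D\,C Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000) 553--594.

\bibitem{HS} M\,J Hopkins, J\,H Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998) 1--49.

\bibitem{HSa} M Hovey, H Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996) 3579--3585.

\bibitem{K} N\,J Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004) 345--370.

\bibitem{KL} N\,J Kuhn, C\,J\,R Lloyd, \emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial $2$--groups}, Amer. J. Math. 146 (2024) 769--812.

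\bibitem{LMS} L\,G Lewis, J\,P May, M Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer (1986).

\bibitem{Mi} P\,A Minh, \emph{Evens norm, transfers and characteristic classes for extraspecial $p$--groups}, Geom. Topol. Monogr. 11 (2007) 179--200.

\bibitem{N} A Neeman, \emph{The connection between the $K$--theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992) 547--566.

\bibitem{St} N Stapleton, \emph{Transchromatic generalized character maps}, Algebr. Geom. Topol. 13 (2013) 171--203.

\end{thebibliography}

\end{document}
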